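\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Ac}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sH}{\mathsf H}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\sN}{\mathsf N}

\begin{document}
\title{Asymptotic linear stability of solitary water waves with vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
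We study the Euler equations linearized about small solitary gravity waves on a sheared current of finite depth, without surface tension. The vorticity need not be small or constant. Suppose its magnitude does not increase with height. Then, apart from the two neutral modes due to translation and change of speed, perturbations decay exponentially in a weighted norm of energy and enstrophy that moves with the wave. Without weights, the spectrum lies on the imaginary axis. The proof uses one further condition, on group velocities, which holds automatically for linear, strictly concave, decreasing and moderately sheared profiles. Conversely, on a strictly monotone current whose vorticity grows in magnitude somewhere, the small solitary waves are spectrally unstable.
\end{abstract}

\section{Introduction}

The water in a river does not move at the same speed at every depth. In 1953 Burns \cite{Bu} found the speed of long waves on a current with an arbitrary velocity profile. Benjamin \cite{Be} then showed formally that just above this speed the current carries a solitary wave, with the same $\operatorname{sech}^2$ shape as on still water. Exact solutions of the Euler equations of this kind were constructed by Ter-Krikorov \cite{TK}, Hur \cite{Hu} and Groves and Wahl\'en \cite{GW1}. For large amplitudes see Wheeler \cite{Wh}, the survey \cite{Su} and the recent paper \cite{CWZ}.

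Whether these waves are stable has remained open. The stability theorems for solitary waves with vorticity that we know of rely on surface tension, and concern constant vorticity \cite{GW2} or concentrated vortices \cite{VWW,SWZ}. They use energy--momentum methods. For pure gravity waves the relevant second variation has infinitely many directions of each sign, even in irrotational flow.

In the irrotational case Pego and Sun \cite{PS} overcame this obstacle at the linear level. They measured perturbations with an exponential weight, as Pego and Weinstein \cite{PW} had done for the Korteweg--de Vries (KdV) equation. Short waves were controlled by a weighted energy estimate behind a Fourier filter. Long waves were controlled by the convergence of an operator bundle to its KdV counterpart, together with the Rouch\'e theorem of Gohberg and Sigal \cite{GS}. Rousset and Sun \cite{RS} extended the result to transverse perturbations, again without vorticity.

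Vorticity raises two new issues. First, the problem no longer reduces to the free surface, and each wave number carries the continuous spectrum of Rayleigh's equation. Second, the current may be unstable by itself. This was studied by Yih \cite{Yi}, Hur and Lin \cite{HL}, Renardy and Renardy \cite{RR} and Liu and Zeng \cite{LZ}. Under a free surface, instability can occur even without an inflection point.

The present paper proves asymptotic linear stability and spectral stability of small solitary waves on currents $U(y)$ with $U'U''\le0$, under a condition on group velocities. The theorems cover constant vorticity of either sign and any size, and every smooth, increasing, strictly concave profile, such as the parabola of laminar channel flow. For strictly monotone currents we also show that $U'U''\le0$ is necessary. To our knowledge these are the first stability results for exact solitary gravity waves with nonzero vorticity and no surface tension. They are stated in section~\ref{s.main}. We do not treat nonlinear stability or non-monotone currents.

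The overall strategy is that of \cite{PS}. What makes it work here is an enlargement of the linearized system, in which vorticity enters through the displacement of the streamlines. The enlarged system is symmetric up to small terms. Its energy is a variable-coefficient form of the functional of Fj{\o}rtoft and Arnold \cite{Fj,Ar}, taken in the frame of the surface current. Its symbol is a pencil $z(I+\xi^2\sN)-\sB$ of bounded self-adjoint operators, and a single Rayleigh quotient controls the surface waves and the continuous spectrum together. No analysis of critical-layer singularities is needed for stability.

\section{Equations of motion and eigenvalue problem}

{\bf Basic equations.}
An incompressible, inviscid fluid of unit density lies between the bottom $y=0$ and a free surface on which the pressure is zero. Gravity is $g>0$. Far from the wave the depth is $1$ and the velocity is $(U(y),0)$, with $U\in C^\infty[0,1]$. The critical speed is the unique $c_0>\max U$ such that
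\begin{equation}\label{burns}
g\int_0^1\frac{ds}{(c_0-U(s))^2}=1.
\end{equation}
It exists because the integral diverges as $c_0\downarrow\max U$. For a wave of speed $c>\max U$ we write
\[
V=U-U(1),\qquad w=c-U,\qquad \bar c=c-U(1),\qquad z_0=c_0-U(1).
\]

In the frame of the wave, let $y=h(x,s)$ be the streamline whose height at infinity is $s$. The Dubreil-Jacotin coordinates $(x,s)$ range over the strip $S=\R\times(0,1)$. The velocity is $-u(1,h_x)$ with $u=w/h_s$, and Bernoulli's law gives the pressure $P=g(1-h)+\frac12w^2-\frac12u^2(1+h_x^2)$. The steady Euler equations become
\begin{equation}\label{steady}
\tfrac12\D_s\bigl(u^2(1+h_x^2)-w^2\bigr)=\D_x(wuh_x),\qquad h|_{s=0}=0,\qquad P|_{s=1}=0.
\end{equation}
With the convention $\operatorname{curl}\mathbf u=\D_y\mathbf u_1-\D_x\mathbf u_2$, the vorticity is $U'(s)$. On the surface we put
\[
\tau(x)=-\D_yP=g+u\,\D_x(uh_x)|_{s=1}.
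\]

{\bf Linearization.}
Let $\mathbf u$ be the Eulerian velocity perturbation and $\psi$ its stream function, which vanishes on the bottom. Let $\eta$ be the perturbation of the surface height. We regard $\psi$ as a function of $(x,s)$, and define $\omega=h_s\operatorname{curl}\mathbf u$ and $v=\mathbf u\cdot(1,h_x)|_{s=1}$. Then
\begin{equation}\label{ell}
\operatorname{div}(\bA\nabla\psi)=\omega,\quad \psi|_{s=0}=0,\quad (\bA\nabla\psi)_2|_{s=1}=v,\qquad
\bA=\begin{pmatrix}h_s&-h_x\\-h_x&(1+h_x^2)/h_s\end{pmatrix}.
\end{equation}
In weak form, for $\phi$ vanishing on the bottom,
\begin{equation}\label{weak}
Q(\psi,\phi):=\iint_S\bA\nabla\psi\cdot\nabla\phi=-\iint_S\omega\phi+\int_\R v\,\phi|_{s=1}.
\end{equation}

The linearized momentum equation is
\[
\D_t\mathbf u+\nabla(\mathbf U\cdot\mathbf u+p)+(\operatorname{curl}\mathbf u)(\mathbf U_2,-\mathbf U_1)+U'(s)(\mathbf u_2,-\mathbf u_1)=0,
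\]
where $\mathbf U$ is the steady velocity, and $p=\tau\eta$ on the surface. Its curl, its tangential component on the surface, and the kinematic condition give
\begin{equation}\label{lin}
\D_tq=\Ac_Eq,\qquad q=\begin{pmatrix}\omega\\v\\\eta\end{pmatrix},\qquad
\Ac_Eq=\D_x\begin{pmatrix}u\omega+U''\psi\\(uv-\tau\eta+U'\psi)|_{s=1}\\(u\eta-\psi)|_{s=1}\end{pmatrix}.
\end{equation}

{\bf Eigenvalue problem.}
For the undisturbed current $h=s$, look for solutions with stream function $e^{i\xi x+\lambda t}\psi(s)$, and define $z$ by
\begin{equation}\label{zdef}
\lambda=i\xi(\bar c-z).
\end{equation}
Thus $z$ is the phase speed relative to the surface current. The result is Rayleigh's problem
\begin{equation}\label{ray}
\psi''-\xi^2\psi=\frac{U''\psi}{V-z},\qquad \psi(0)=0,\qquad z^2\psi'(1)=(g-zU'(1))\psi(1).
\end{equation}
If $Z=\psi/(z-V)$ is regular, this takes Howard's form \cite{Ho}
\begin{equation}\label{how}
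\bigl((z-V)^2Z'\bigr)'=\xi^2(z-V)^2Z,\qquad z^2Z'(1)=gZ(1).
\end{equation}

\section{Main results}\label{s.main}

{\bf Weighted norms.}
For $\mu\ge0$ let $\ZZ_\mu$ be the space of $q$ with
\[
e^{\mu x}q\in L^2(S)\times H^{-1/2}(\R)\times L^2(\R).
\]
For small $\mu$, the Lax--Milgram lemma and the trace theorem show that \eqref{ell} determines $\psi$, and that $\|q\|^2_{\ZZ_\mu}$ is equivalent to
\[
\iint e^{2\mu x}\bigl(|\mathbf u|^2+|\operatorname{curl}\mathbf u|^2\bigr)\,dx\,dy+\int e^{2\mu x}|\eta|^2dx .
\]
All operators are given their maximal domains, with derivatives taken in the sense of distributions.

{\bf The current and its group velocities.}
Our first hypothesis is
\begin{itemize}
\item[(H1)] $U'U''\le0$ on $[0,1]$. Equivalently, $|U'|$ is nonincreasing.
\end{itemize}
Then $U$ is monotone, $U'\ne0$ wherever $V\ne0$, and $VU''\ge0$. Hence
\begin{equation}\label{sigma}
d\sigma=VU''\,ds+g\,\delta_{s=1}
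\end{equation}
is a positive measure on $[0,1]$. A \emph{neutral wave} is a nonzero solution $\psi\in H^2(0,1)$ of \eqref{ray} with $\xi=k>0$ and real $z\ne0$, for which $Z=\psi/(z-V)\in L^2(\sigma)$. Its group velocity relative to the surface current is defined by
\begin{equation}\label{group}
G=z\,\frac{1-rk^2}{1+rk^2},\qquad r=\frac{\int|\psi|^2ds}{\int|\psi'|^2ds+\int|Z|^2d\sigma}.
\end{equation}
On a smooth branch of waves this equals $d(kz)/dk$. The weight is useful only if no wave outruns the solitary wave. We need to assume this for one class of waves:
\begin{itemize}
\item[(H2)] Every neutral wave with $V(0)<z<0$ has $G<z_0$.
\end{itemize}

\begin{prop}\label{p.H2}
Assume {\rm(H1)}. Then {\rm(H2)} holds in each of the following cases:
{\rm(a)} $U$ is nonincreasing; {\rm(b)} $U''\equiv0$; {\rm(c)} $U''<0$ on $(0,1)$; {\rm(d)} $2(U(1)-U(0))^2\le g$.
\end{prop}

{\bf Scaling.}
Put $w_*=c_0-U$, $\Theta(x)=\operatorname{sech}^2(x/2)$, and
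\begin{equation}\label{consts}
\zeta(s)=\int_0^sw_*^{-2},\qquad I_0=\int_0^1w_*^2\zeta^2,\qquad
\gamma=\frac{I_0}{2\int_0^1w_*^{-3}},\qquad A=\frac{I_0}{\int_0^1w_*^{-4}}.
\end{equation}
The solitary waves have speed $c=c_0+\gamma\eps^2+O(\eps^4)$ and streamlines $h\approx s+\eps^2A\Theta(\eps x)\zeta(s)$; see Theorem~\ref{t.prof}. Throughout, $\alpha\in(0,\frac12)$ is fixed and $a=\alpha\eps$.

{\bf Neutral modes.}
Let $q_x$ and $q_c$ be the perturbations given, respectively, by
\begin{equation}\label{modes}
(\psi,\eta)=(uh_x,\ h_x|_{s=1}),\qquad (\psi,\eta)=(h-s+uh_c,\ h_c|_{s=1}).
\end{equation}
They arise from translating the wave and from varying its speed. They lie in $\ZZ_a$, and $\Ac_Eq_x=0$, $\Ac_Eq_c=-q_x$ (appendix~\ref{a.modes}).

{\bf Results.}

\begin{theorem}[Asymptotic stability with weights]\label{t.main}
Assume {\rm(H1)} and {\rm(H2)}. For all sufficiently small $\eps>0$ the following hold.
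\begin{itemize}
\item[(i)] $\Ac_E$ generates a $C^0$ semigroup on $\ZZ_a$.
\item[(ii)] Its only spectrum in $\re\lambda\ge-\frac12\gamma\alpha\eps^3$ is the eigenvalue $0$, which has algebraic multiplicity two.
\item[(iii)] There are bounded linear functionals $\ell_1,\ell_2$ on $\ZZ_a$, and constants $K_\eps$ and $\beta>\frac12\gamma\alpha\eps^3$, such that for all $q\in\ZZ_a$ and $t\ge0$,
\[
\bigl\|e^{t\Ac_E}q-\ell_1(q)\,q_x-\ell_2(q)\,(q_c-tq_x)\bigr\|_{\ZZ_a}\le K_\eps e^{-\beta t}\|q\|_{\ZZ_a}.
\]
\end{itemize}
\end{theorem}

\begin{theorem}[Spectral stability without weights]\label{t.nowt}
Assume {\rm(H1)} and {\rm(H2)}. For all sufficiently small $\eps>0$, the spectrum of $\Ac_E$ in $\ZZ_0$ is contained in the imaginary axis.
\end{theorem}

\begin{theorem}[Instability]\label{t.inst}
Suppose that $U'\ne0$ on $[0,1]$ and that $U'U''>0$ at some point. Then there is $\beta_0>0$ such that, for all sufficiently small $\eps>0$, the spectrum of $\Ac_E$ meets $\{\re\lambda\ge\beta_0\}$, both in $\ZZ_0$ and in $\ZZ_a$.
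\end{theorem}

The initial vorticity perturbation in Theorem~\ref{t.main} is arbitrary; it need not be a rearrangement of the steady vorticity. Together the theorems show that (H1) is necessary and sufficient for stability when $U'<0$, and also when $U'>0$ and condition (d) holds. Among currents with $U'\neq0$, the only ones left undecided are strongly sheared concave profiles for which $U''$ has interior zeros and (H2) fails.

Until section~\ref{s.inst} we assume (H1), and we assume (H2) except in the proof of Proposition~\ref{p.H2}. The letter $K$ denotes constants independent of $\eps$, unless we say otherwise.

\section{Solitary wave profiles}

The existence of the waves is known \cite{TK,Hu,GW1}. We need the following weighted form of it, which is proved in appendix~\ref{a.prof} for every smooth $U$.

\begin{theorem}\label{t.prof}
Fix $m\ge6$. For small $\eps>0$ there is a speed $c=c_0+\gamma\eps^2+O(\eps^4)$ and a solution $h=s+\eps^2H(\eps x,s)$ of \eqref{steady}, even in $x$, with
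\[
\|\cosh(2\alpha x)\,(H-A\Theta\zeta)\|_{H^m(S)}\le K\eps .
\]
Both $c$ and $H$ depend smoothly on $\eps>0$, the latter in this norm, and $dc/d\eps>0$.
\end{theorem}

In particular, the derivatives of $h-s$ of order at most four are $O(\eps^2e^{-2a|x|})$, and those that include an $x$-derivative are $O(\eps^3e^{-2a|x|})$. Also $\tau-g$ and $\tau'$ are $O(\eps^4e^{-2a|x|})$.

\section{Transforming the system}

{\bf The enlarged system.}
Put $b=\bar c/h_s$, so that $u=b-V/h_s$. We differentiate \eqref{weak} in time and use \eqref{lin}. The terms containing $b$ combine by \eqref{weak} again, and we obtain
\begin{equation}\label{Qt}
\D_tQ(\psi,\phi)=-Q(\psi,b\phi_x)-\iint U'(\psi\phi_x)_s-\iint\frac V{h_s}\,\omega\phi_x+\int\tau\eta\,\phi_x|_{s=1}.
\end{equation}
The vertical displacement $Z$ of the streamlines obeys $Z_t=\D_x(uZ-\psi)$. On the surface this is the equation for $\eta$. In the interior, $-U''Z$ obeys the equation for $\omega$. We therefore regard $Z$ as a function in $L^2(\sigma)$ whose value on the atom $s=1$ is $\eta$. Set $\rho=1/h_s$ for $s<1$, and $\rho=\tau/g$ on the atom.

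Let
\[
\HH=\{\psi\in H^1(S):\psi|_{s=0}=0\}\times L^2(\R;L^2(\sigma)),
\]
and let $\HH'$ be its dual, the second factor being identified with its own dual. Write $\HH_\mu=e^{-\mu x}\HH$ and $\HH'_\mu=e^{-\mu x}\HH'$. For $X=(\psi,Z)$ define bounded operators $M,C\colon\HH\to\HH'$ by
\begin{align*}
MX&=\bigl(Q(\psi,\cdot),\ Z\bigr),\\
CX&=\Bigl(\phi\mapsto Q(\psi,b\phi)+\iint U'(\psi\phi)_s-\iint\rho Z\phi\,d\sigma\,dx,\ \ uZ-\psi\Bigr).
\end{align*}
If $\omega=-U''Z$, then $Y=MX$ satisfies $Y_t=\Ac Y$, where
\begin{equation}\label{Adef}
\Ac=\D_x\KK,\qquad \KK=CM^{-1}.
\end{equation}
We study $\Ac$ on the whole of $\HH'_\mu$, with no constraint between $\psi$ and $Z$.

{\bf Equivalence.}
Let $T(t)$ be the solution operator of $\omega_t=\D_x(u\omega)$. Multiplying this equation by $e^{2\mu x}u\bar\omega$ gives
\begin{equation}\label{transp}
\|e^{\mu x}T(t)\omega\|_{L^2}\le Ke^{-\mu t\min u}\|e^{\mu x}\omega\|_{L^2}\qquad(t\ge0).
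\end{equation}

\begin{lemma}\label{l.equiv}
Let $q(0)\in\ZZ_\mu$ and $\omega_0(t)=T(t)\omega(0)$. Let $Y(0)=M(\psi(0),Z(0))$, where $Z(0)=0$ for $s<1$ and $Z(0)=\eta(0)$ on the atom. Then the solutions $q\in C([0,\infty);\ZZ_\mu)$ of \eqref{lin} correspond one-to-one to the solutions $Y\in C([0,\infty);\HH'_\mu)$ of
\begin{equation}\label{forced}
Y_t=\Ac Y+\bigl(\D_x(V\omega_0/h_s),\,0\bigr).
\end{equation}
Corresponding solutions have the same $\psi$ and $\eta$, and
\begin{equation}\label{omega}
\omega(t)=\omega_0(t)+\int_0^tT(t-t')\,U''\psi_x(t')\,dt'.
\end{equation}
\end{lemma}

\begin{proof}
Given $q$, let $Z=-\int_0^tT(t-t')\psi_x\,dt'$ for $s<1$. Then \eqref{omega} holds and says that $\omega=\omega_0-U''Z$. Inserting this in \eqref{Qt} gives \eqref{forced}.

Conversely, given $Y$, define $\omega$ by \eqref{omega}. The second component of \eqref{forced} shows that $V\omega=V\omega_0-VU''Z$, so \eqref{Qt} holds. Take $\phi$ in \eqref{Qt} with compact support in $S$, and use the equation for $\omega$. We find that $f=\omega-\operatorname{div}(\bA\nabla\psi)$ satisfies $f_t=\D_x(bf)$. Since $f(0)=0$, we have $f=0$. Thus \eqref{weak} defines $v$, with $e^{\mu x}v\in H^{-1/2}$, and \eqref{Qt} for general $\phi$ is the equation for $v$.
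\end{proof}

\section{Estimates on commutators}

In this section $h$ and $\tau$ are any coefficients for which $\delta=\|h-s\|_{C^3}+\|\tau-g\|_{C^1}$ is small, and $0\le\mu\le a$. For the solitary wave, $\delta\le K\eps^2$. A subscript $\mu$ denotes conjugation by the weight, as in $M_\mu=e^{\mu x}Me^{-\mu x}$. A superscript $0$ refers to the coefficients $h=s$, $\tau=g$, with the same $c$. We give $\HH'$ the norm $\|Y\|^2=\ip{Y,(M^0)^{-1}Y}$. By the Poincar\'e inequality $M_\mu$ is uniformly invertible. Put $\PP=\KK_\mu-\KK^0_\mu$.

\begin{lemma}\label{l.comm}
In the operator norm on $\HH'$:
\begin{itemize}
\item[(a)] $\|\PP\|+\|[\D_x,\PP]\|\le K\delta$.
\item[(b)] $\|\Ac_\mu-\Ac\|\le K\mu$ and $\|(\Ac_\mu-\Ac)-(\Ac^0_\mu-\Ac^0)\|\le K\mu\delta$.
\item[(c)] For the solitary wave and $\mu=a$, we have $\PP=\eps^2\PP_1\Theta(\eps x)+O(\eps^3)$. Here $\PP_1$ is a bounded Fourier multiplier in $x$, independent of $\eps$, with continuous operator-valued symbol.
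\end{itemize}
\end{lemma}

\begin{proof}
The operators $M_\mu-M^0_\mu$ and $C_\mu-C_\mu^0$ are $O(\delta)$ from $\HH$ to $\HH'$. So are their commutators with $\D_x$, which are obtained by differentiating the coefficients. Part (a) follows from
\begin{equation}\label{Pform}
\PP=\bigl[(C_\mu-C^0_\mu)-\KK^0_\mu(M_\mu-M^0_\mu)\bigr]M_\mu^{-1}.
\end{equation}

For (b), note that $M_\mu-M$ is given by the form
\[
\mu\iint\bigl[\phi\,(\bA\nabla\psi)_1-\psi\,(\bA\nabla\phi)_1\bigr]-\mu^2\iint\bA_{11}\psi\phi .
\]
Replace $\phi$ by $\phi_x$ and integrate the second term by parts in $x$. This shows that $\D_x(M_\mu-M)$ is $O(\mu)$ from $\HH$ to $\HH'$, and differs from its flat counterpart by $O(\mu\delta)$. The same holds for $\D_x(C_\mu-C)$, since only the term $Q(\psi,b\phi)$ contributes to it. Now use
\begin{equation}\label{Adiff}
\Ac_\mu-\Ac=\bigl[-\mu C_\mu+\D_x(C_\mu-C)-\KK\D_x(M_\mu-M)-[\D_x,\KK](M_\mu-M)\bigr]M_\mu^{-1}.
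\end{equation}

For (c), Theorem~\ref{t.prof} shows that each coefficient of $M$ and $C$ equals its flat value, plus $\eps^2\Theta(\eps x)$ times a fixed function of $s$, plus $O(\eps^3)$. In \eqref{Pform} we may therefore set $\mu=0$ and $c=c_0$, and replace $M_\mu^{-1}$ by $(M^0)^{-1}$, with error $O(\eps^3)$. The commutators of $\Theta(\eps x)$ with the constant-coefficient operators that appear are $O(\eps)$, so this factor can be moved to the right.
\end{proof}

For $Y=M(\psi,Z)$ define the energy
\[
\|Y\|_*^2=Q(\psi,\bar\psi)+\iint\rho|Z|^2d\sigma\,dx .
\]
Its inner product differs from that of $\HH'$ by $O(\delta)$. If $\D_xY\in\HH'$, then
\begin{align}
\re\ip{\Ac Y,Y}_*={}&\tfrac12\iint(b\bA)_x\nabla\psi\cdot\nabla\bar\psi-\re\iint\bar\psi_x\,\bA\nabla\psi\cdot\nabla b\notag\\
&+\tfrac12\iint(\rho u_x-\rho_xu)|Z|^2d\sigma\,dx .\label{energy}
\end{align}
Indeed, $\iint U'(\psi\bar\psi_x)_s$ and $\iint\rho(Z\bar\psi_x-\psi_x\bar Z)\,d\sigma\,dx$ are purely imaginary, and the other terms are integrated by parts in $x$. In particular
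\begin{equation}\label{skew}
|\re\ip{\Ac Y,Y}_*|\le K\delta\|Y\|^2 .
\end{equation}

\section{Symbol expansions and estimates}

\subsection{The symbol as a self-adjoint pencil}

Let $\sH=\{\psi\in H^1(0,1):\psi(0)=0\}\times L^2(\sigma)$, with norm $\|X\|^2=\int|\psi'|^2ds+\int|Z|^2d\sigma$. We identify $\sH$ with its dual by this inner product. Define bounded self-adjoint operators on $\sH$ by
\begin{align*}
\ip{\sN X,X}&=\int|\psi|^2ds,\\
\ip{\sB X,X}&=-\int U'(|\psi|^2)'ds+\int\bigl(2\re Z\bar\psi+V|Z|^2\bigr)d\sigma .
\end{align*}
With $\xi=k+i\mu$, the symbols of $M^0_\mu$ and $C^0_\mu$ are $\sM(\xi)=I+\xi^2\sN$ and $\bar c\,\sM(\xi)-\sB$. For $\xi\ne0$ and $z$ as in \eqref{zdef}, the symbol of $\lambda-\Ac^0_\mu$ is therefore
\begin{equation}\label{pencil}
-i\xi\,\sL\,\sM(\xi)^{-1},\qquad \sL=z\sM(\xi)-\sB .
\end{equation}
The equation $\sL X=0$ says that
\begin{gather*}
(z-V)Z=\psi,\qquad z(\xi^2\psi-\psi'')=U''\psi+VU''Z,\\
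z\psi'(1)=gZ(1)-U'(1)\psi(1).
\end{gather*}
For $z\ne0$ this is equivalent to \eqref{ray}. Thus for $\xi=k>0$ and real $z\neq0$, the null vectors of $\sL$ are exactly the neutral waves.

The operator $\sN$ is compact and nonnegative. The operator $\sB$ is a compact perturbation of $(\psi,Z)\mapsto(0,VZ)$, so its spectrum above $\max V\ge0$ is discrete. Solving \eqref{how} with $\xi=0$ and using \eqref{burns}, we see that this spectrum consists of the simple eigenvalue $z_0$ alone. Its unit eigenvector $e$ is a multiple of $(w_*\zeta,\zeta)$. Let $\Pi$ be the orthogonal projection onto $e$, and put $n=\ip{\sN e,e}>0$.

\subsection{Group velocities}

\begin{lemma}\label{l.group}
We have $z_0n=\gamma$. Every neutral wave with $z<0$ has $G<z_0$.
\end{lemma}

\begin{proof}
Let $\psi$ be a real solution of \eqref{ray} with $\xi=k\ge0$, where either $z>\max V$, or $z<0$ and $z\le\min V$. Then $Z=\psi/(z-V)\in H^2$. In the borderline case $z=V(0)$ this follows from Hardy's inequality, since $\psi(0)=0$ and $U'(0)>0$. Multiply \eqref{how} by $Z$ and by $Z/(z-V)$, and expand $\int\psi'^2$. This gives
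\begin{gather*}
\int(z-V)^2(Z'^2+k^2Z^2)=gZ(1)^2,\\
\int(z-V)(Z'^2+k^2Z^2)=\frac gzZ(1)^2-\int U'ZZ',\\
\int\psi'^2=\int(z-V)^2Z'^2+\int(z-V)U''Z^2-zU'(1)Z(1)^2 .
\end{gather*}
Combining these identities, we obtain
\begin{equation}\label{mass}
\ip{\sM(k)X,X}=2z\int(z-V)(Z'^2+k^2Z^2)-zU'(0)Z(0)^2 .
\end{equation}
For $k=0$, $z=z_0$ and $Z=\zeta$, the right side is $2z_0\int w_*^{-3}$, while $\int\psi^2=I_0$. Hence $z_0n=\gamma$.

Now let $z<0$ and $z\le\min V$. The last term of \eqref{mass} is nonnegative, since $Z(0)=0$ unless $z=V(0)$. So $\ip{\sM(k)X,X}\ge2|z|k^2\int\psi^2/(\max V-z)$, and
\[
G=z+\frac{2|z|k^2\int\psi^2}{\ip{\sM(k)X,X}}\le\max V<z_0 .
\]
The remaining negative values of $z$ are covered by (H2).
\end{proof}

The next fact is classical, and does not use (H1).

\begin{lemma}\label{l.van}
Suppose $V=z$ at exactly one point $s_c\in(0,1)$, and $U'(s_c)\ne0$. Let $\psi\in H^1$ solve $\psi''-\nu\psi=U''\psi/(V-z)$ on $(0,1)$, with $\re\nu>0$ and $\psi(0)=\psi(s_c)=0$. Then $\psi\equiv0$.
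\end{lemma}

\begin{proof}
Hardy's inequality gives $Z=\psi/(z-V)\in L^2$. Hence $\psi\in H^2$ and $Z\in H^1$. Multiplying the equation by $\bar\psi$ gives $\int_0^{s_c}(z-V)^2(|Z'|^2+\nu|Z|^2)=0$. So $\psi=0$ on $[0,s_c]$, and $\psi'(s_c)=0$. For $s>s_c$ we have $|Z(s)|\le K\max_{[s_c,s]}|\psi'|$, and Gronwall's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.H2}]
In case (a) the interval $V(0)<z<0$ is empty. In case (b), $\psi$ is a multiple of $\sinh ks$, so $rk^2<1$ and $G<0$ for $z<0$. In case (c), the condition $Z\in L^2(\sigma)$ forces $\psi$ to vanish where $V=z$. By Lemma~\ref{l.van} there is then no neutral wave with $V(0)<z<0$.

In case (d) we may assume $\Delta=U(1)-U(0)>0$. Concavity gives $-V\le\Delta(1-s)$, so $g\int(\Delta-V)^{-2}\ge g/(2\Delta^2)\ge1$. Hence $z_0\ge\Delta>|z|\ge G$.
\end{proof}

\subsection{High-frequency estimates}

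Put $c_1=\frac12(z_0-\max V)>0$.

\begin{lemma}\label{l.high}
There is $\kappa\ge1$, independent of small $\eps$ and of $\mu\in[0,a]$, such that $\re\ip{\Ac^0_\mu Y,Y}\le-c_1\mu\|Y\|^2$ whenever $\D_xY\in\HH'$ and $\hat Y$ is supported in $|k|\ge\kappa$.
\end{lemma}

\begin{proof}
Write $\hat Y(k)=\sM(k)^{1/2}y(k)$, so that $\|Y\|$ is the $L^2(\R;\sH)$ norm of $y$, up to a constant factor. On $y$ the symbol acts as
\[
i\xi(\bar c-\sB_k)+i\xi(\xi^2-k^2)\,\sB_k\sN\sM(\xi)^{-1},\qquad \sB_k=\sM(k)^{-1/2}\sB\,\sM(k)^{-1/2}.
\]
If $\int|\psi'|^2+k^2|\psi|^2=1$ and $|k|\ge1$, then $\sup|\psi|\le K|k|^{-1/2}$. Hence $\sB_k$ is within $K|k|^{-1/2}$ of the map $(\psi,Z)\mapsto(0,VZ)$. So the real part of the first term is at most $\mu(-\bar c+\max V+K|k|^{-1/2})$.

The operator $\xi(\xi^2-k^2)\sN\sM(\xi)^{-1}$ has norm at most $K\mu$, and its range lies in the subspace $Z=0$. So the second term has norm at most $K\mu|k|^{-1/2}$. Since $\bar c>z_0$, it suffices to take $\kappa$ large.
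\end{proof}

\subsection{Bounded frequencies and the KdV limit}

We fix this $\kappa$, and introduce the KdV scaling
\[
\xi=\eps\tilde\xi,\quad \tilde\xi=\tilde k+i\alpha,\qquad \lambda=\gamma\eps^3\Lambda,\qquad \Lambda\in\Omega:=\{\re\Lambda\ge-\alpha/2\}.
\]
Put $d=1+\tilde\xi^2-\Lambda/(i\tilde\xi)$. Since
\[
-\re(i\tilde\xi d)=\re\Lambda+\alpha(1-\alpha^2)+3\alpha\tilde k^2\ge\tfrac14\alpha(1+\tilde k^2),
\]
we have
\begin{equation}\label{dbound}
|d^{-1}|\le K(1+|\tilde k|)^{-1},\qquad d^{-1}\to0\ \text{ as }|\tilde k|+|\Lambda|\to\infty,\ \Lambda\in\Omega .
\end{equation}

\begin{prop}\label{p.low}
For small $\eps$ the following hold.
\begin{itemize}
\item[(a)] If $\xi=k+ia$, $|k|\le\kappa$ and $\Lambda\in\Omega$, then $\sL$ is invertible. Uniformly in this range,
\[
\|\eps^2\sL^{-1}-(\gamma d)^{-1}\Pi\|\to0\quad\text{as }\eps\to0 .
\]
\item[(b)] The symbol of $\lambda-\Ac^0_\mu$ is invertible for $|k|\le\kappa$, $0\le\mu\le a$ and $\re\lambda>0$.
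\end{itemize}
\end{prop}

\begin{proof}
The adjoint of $\sL$ is its complex conjugate, so $\sL$ is invertible as soon as it is bounded below. For a unit vector $X$ put $r=\ip{\sN X,X}$ and $p=\ip{\sB X,X}\le z_0$. Then
\begin{equation}\label{quot}
z(1+r\xi^2)=p+\ip{\sL X,X}.
\end{equation}
By \eqref{zdef}, it follows that for $\xi=k+i\mu$,
\begin{equation}\label{relam}
\re\lambda=-\mu(\bar c-\Gamma)+O(|\xi|\,\|\sL X\|),\qquad \Gamma=\frac{p\,(1-r|\xi|^2)}{|1+r\xi^2|^2}.
\end{equation}

1. Consider a sequence along which $\eps\to0$, $0\le\mu\le a$, $|k|\le\kappa$, $\sL X\to0$ and $\liminf\Gamma\ge z_0$. We claim that $k\to0$ and $r\to n$.

Pass to a subsequence along which $k$, $r$, $p$ converge and $X\rightharpoonup X_\infty$. We use the same letters for the limits. By \eqref{quot}, $z$ tends to the real number $p/(1+rk^2)$, and $\Gamma$ tends to $z(1-rk^2)/(1+rk^2)$. Also $(z\sM(k)-\sB)X_\infty=0$. Since $\sN$ is compact, $r=\ip{\sN X_\infty,X_\infty}$.

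Suppose $z<0$. Then $\lim\Gamma>0$ requires $rk^2>1$. So $X_\infty\neq0$ is a neutral wave with wave number $|k|$. Its ratio in \eqref{group} is $r/\|X_\infty\|^2\ge r$. For $z<0$ the group velocity increases with this ratio, so $G\ge\lim\Gamma\ge z_0$. This contradicts Lemma~\ref{l.group}.

Hence $z\ge0$, and $z_0\le\lim\Gamma\le p/(1+rk^2)$. This forces $p=z_0$ and $rk^2=0$. As $z_0$ is the isolated top eigenvalue of $\sB$, we get $(I-\Pi)X\to0$. Thus $r=n>0$ and $k=0$, as claimed. Far out in any such sequence we therefore have
\begin{equation}\label{Gup}
\Gamma\le p\,\frac{1-r(k^2+\mu^2)}{(1-r\mu^2)^2},\qquad 0<p\le z_0 .
\end{equation}

2. Now let $\mu=a$ and $\Lambda\in\Omega$, and suppose $\|\sL X\|\le K\eps^2$ along a sequence with $\eps\to0$. By \eqref{relam}, $\Gamma\ge z_0-K(\eps^2+\eps|k|)$. So step 1 applies, and \eqref{Gup} yields
\[
(z_0-p)+k^2\le K(\eps^2+\eps|k|).
\]
Hence $k=O(\eps)$ and $p=z_0+O(\eps^2)$. Then $z=z_0+O(\eps^2)$ by \eqref{quot}, and $\lambda=O(\eps^3)$. In other words, $(\tilde k,\Lambda)$ stays bounded.

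3. It suffices to prove (a) along sequences on which $(\tilde k,\Lambda)$ is either bounded or tends to infinity. In the second case $\eps^2\|\sL^{-1}\|\to0$ by step 2, and $d^{-1}\to0$. In the first case
\[
\sL=z_0-\sB+\eps^2\Bigl[\gamma\Bigl(1-\frac\Lambda{i\tilde\xi}\Bigr)+z_0\tilde\xi^2\sN\Bigr]+O(\eps^4).
\]
The operator $z_0-\sB$ vanishes on $e$ and is invertible on $e^\perp$. Since $z_0n=\gamma$, the Schur complement on $e$ is $\eps^2\gamma d+O(\eps^4)$. Thus $\eps^2\sL^{-1}=(\gamma d)^{-1}\Pi+O(\eps^2)$.

4. Part (b) is trivial for $\xi=0$. If $\xi\ne0$ and $\sL$ is not invertible, there are unit vectors with $\|\sL X\|$ as small as we please. Then \eqref{relam} shows that $\mu>0$, and that $X$ can be chosen with $\Gamma\ge\bar c$. If this happened for a sequence $\eps\to0$, step 1 and \eqref{Gup} would give
\[
z_0+\gamma\eps^2+O(\eps^4)=\bar c\le\frac{z_0}{1-r\mu^2}\le z_0+\gamma\alpha^2\eps^2(1+o(1)).
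\]
This is impossible because $\alpha<1$.
\end{proof}

\section{Semigroup generation and reduction by elimination}

\begin{lemma}\label{l.gen}
For small $\delta$ and $0\le\mu\le a$, the operator $\Ac_\mu$ generates a $C^0$ semigroup on $\HH'$, and $\{Y:\D_xY\in\HH'\}$ is a core.
\end{lemma}

\begin{proof}
By Lemma~\ref{l.comm}(b) we may take $\mu=0$. We follow Friedrichs' argument for symmetric systems. With $J_j=(1-\D_x/j)^{-1}$,
\[
[\Ac,J_j]=(I-J_j)[\D_x,\KK]J_j\to0\quad\text{strongly as }j\to\infty .
\]
This proves the core property. So \eqref{energy} and \eqref{skew} hold on the maximal domain, and there $\Ac$ is skew-symmetric for $\ip{\cdot,\cdot}_*$ up to a bounded operator.

For large real $\lambda$, let $Y'$ be orthogonal to the range of $\lambda-\Ac$. Testing against the core shows that $\Ac Y'=-\lambda Y'+BY'$ as distributions, where $B$ is bounded independently of $\lambda$. Hence $Y'$ lies in the domain, and \eqref{skew} gives $Y'=0$. The Lumer--Phillips theorem now applies.
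\end{proof}

By Lemma~\ref{l.equiv}, equation \eqref{lin} is uniquely solvable in $\ZZ_\mu$ and defines a $C^0$ semigroup. Its generator is a restriction of $\Ac_E$. Uniqueness makes $\lambda-\Ac_E$ injective for large $\lambda$, so the two coincide. This proves Theorem~\ref{t.main}(i).

As in \cite{PS}, let $\pi_o$ be the sharp Fourier cutoff to $|k|\le\kappa$, and let $\pi_i=I-\pi_o$. These projections commute with $\Ac^0_\mu$, and $\Ac_\mu=\Ac^0_\mu+(\D_x-\mu)\PP$. By Lemma~\ref{l.comm}(a),
\begin{equation}\label{cross}
\|\pi_o(\D_x-\mu)\PP\|+\|(\D_x-\mu)\PP\pi_o\|\le K\delta .
\end{equation}
So $\pi_i\Ac_\mu\pi_i$ is a bounded perturbation of $\Ac_\mu$, and it generates a semigroup on $\pi_i\HH'$. For $Y=\pi_iY$ in its domain, \eqref{skew}, \eqref{cross} and Lemmas~\ref{l.comm}(b) and~\ref{l.high} give
\[
\re\ip{\pi_i\Ac_\mu Y,Y}_*\le(-c_1\mu+K\delta)\|Y\|_*^2 .
\]
Its resolvent $R_i(\lambda)$ on $\pi_i\HH'$ therefore exists and satisfies
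\begin{equation}\label{Ri}
\|R_i(\lambda)\|\le\frac2{\re\lambda+c_1\mu-K\delta}
\end{equation}
whenever the denominator is positive.

Now take the solitary wave, with $\mu=a$ and $\Lambda\in\Omega$. Then $\|R_i\|\le K/\eps$. By \eqref{pencil} and Proposition~\ref{p.low}, the resolvent $R_o$ of $\Ac^0_a$ on $\pi_o\HH'$ is $O(\eps^{-3})$, and $R_o(\D_x-a)$ has symbol $-\sM\sL^{-1}$. Write $Y_o=\pi_oY$, and so on. The equation $(\lambda-\Ac_a)Y=F$ is equivalent to
\begin{align}
Y_i&=R_i\bigl(F_i+\pi_i(\D_x-a)\PP Y_o\bigr),\label{elim1}\\
W(\lambda)Y_o&=R_oF_o-\sM\sL^{-1}\pi_o\PP R_iF_i,\label{elim2}
\end{align}
where
\begin{equation}\label{Wdef}
W(\lambda)=I+\sM\sL^{-1}\pi_o\bigl(\PP+\PP R_i\pi_i(\D_x-a)\PP\bigr)\pi_o .
\end{equation}
On $|k|\le\kappa$ the norms of $\HH'$ and $L^2(\R;\sH)$ are equivalent. So we may regard $W$ as an analytic bundle of bounded operators on $L^2(\R;\sH)$, equal to the identity on high frequencies.

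\section{KdV scaling and bundle limit}

Let $\widetilde W(\Lambda)$ be the conjugate of $W(\gamma\eps^3\Lambda)$ by the unitary dilation $\tilde x=\eps x$. We write $d^{-1}$ also for the Fourier multiplier with this symbol.

\begin{prop}\label{p.lim}
As $\eps\to0$, uniformly for $\Lambda\in\Omega$ and in operator norm,
\[
\widetilde W(\Lambda)\to W_0(\Lambda):=I+(\gamma d)^{-1}\,\Pi\PP_1(0)\,\Theta .
\]
Moreover $\ip{\PP_1(0)e,e}=-3\gamma$.
\end{prop}

\begin{proof}
The term of \eqref{Wdef} that contains $R_i$ is $O(\eps^{-2}\cdot\eps^2\cdot\eps^{-1}\cdot\eps^2)=O(\eps)$. By Lemma~\ref{l.comm}(c),
\[
W=I+\eps^2\sM\sL^{-1}\PP_1\,\pi_o\Theta(\eps x)\pi_o+O(\eps).
\]
Proposition~\ref{p.low}(a), the bound \eqref{dbound} and the continuity of $\sM$ and $\PP_1$ at $0$ show that the symbol of $\eps^2\sM\sL^{-1}\PP_1\pi_o$ converges uniformly to $(\gamma d)^{-1}\Pi\PP_1(0)$. It remains to remove the last cutoff. After dilation, $\pi_i$ restricts to $|\tilde k|>\kappa/\eps$, so it is $O(\eps)$ from $L^2$ to $H^{-1}$. Multiplication by $\Theta$ is bounded on $H^{-1}$, and $d^{-1}$ is uniformly bounded from $H^{-1}$ to $L^2$. This proves the convergence.

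The coefficient is determined by the translation mode. By appendix~\ref{a.modes}, $Y_x=M(uh_x,h_x)$ lies in the kernel of $\Ac$. Hence $W(0)\pi_oe^{ax}Y_x=0$. By Theorem~\ref{t.prof}, this null vector, once dilated and suitably normalized, converges to $e^{\alpha\tilde x}\Theta'(\tilde x)\,e$. Passing to the limit, we get
\[
\gamma(1-\D^2)\Theta'+\ip{\PP_1(0)e,e}\,\Theta\Theta'=0 .
\]
But $\Theta-\Theta''=\frac32\Theta^2$, so $(1-\D^2)\Theta'=3\Theta\Theta'$.
\end{proof}

Relative to the splitting $\sH=\mathbb Ce\oplus e^\perp$, the bundle $W_0$ is triangular. Its second diagonal entry is the identity. Its first is $I-3d^{-1}\Theta$, which is the conjugate by $e^{\alpha\tilde x}$ of the KdV bundle
\begin{equation}\label{kdv}
I+(\Lambda-\D+\D^3)^{-1}\D\,(3\Theta\,\cdot\,).
\end{equation}

\section{Analysis of resolvent and eigenvalues}

We use three published results. A \emph{root vector of order $j$} for a bundle $W$ at $\lambda_0$ is an analytic function $y$ with $y(\lambda_0)\ne0$ such that $W(\lambda)y(\lambda)$ vanishes to order $j$ at $\lambda_0$. If one exists, the null multiplicity of $\lambda_0$ is at least $j+\dim\ker W(\lambda_0)-1$.

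\begin{itemize}
\item[(A)] (Gohberg and Sigal \cite{GS}; see also \cite[Ch.~XI]{GGK}.) Let $W_1,W_2$ be analytic and Fredholm of index zero on and inside a simple closed rectifiable contour. Suppose that on the contour $W_1$ is invertible and $\|W_1^{-1}(W_2-W_1)\|<1$. Then $W_1$ and $W_2$ have the same total null multiplicity inside. Moreover $W_2^{-1}$ is meromorphic there, with principal parts of finite rank.
\item[(B)] (\cite[Appendix C]{PS}, after rescaling; see also \cite{PW}.) Let $0<\alpha<1$. In $e^{-\alpha x}L^2(\R)$ the bundle \eqref{kdv} is invertible for $\re\Lambda>-\alpha(1-\alpha^2)$, except at $\Lambda=0$, where its null multiplicity is two.
\item[(C)] (Gearhart and Pr\"uss \cite{Pr}.) Suppose the generator of a $C^0$ semigroup on a Hilbert space has a uniformly bounded resolvent on $\re\lambda\ge-\beta_1$. Then the semigroup is $O(e^{-\beta t})$ for some $\beta>\beta_1$.
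\end{itemize}

\begin{prop}\label{p.ext}
For small $\eps$, the spectrum of $\Ac$ in $\HH'_a$ meets $\gamma\eps^3\Omega$ only at $0$. This is an isolated eigenvalue, and its spectral subspace is spanned by the vectors $Y_x,Y_c$ of appendix~\ref{a.modes}. On the spectral complement, $e^{t\Ac}=O(e^{-\beta t})$ for some $\beta>\frac12\gamma\alpha\eps^3$.
\end{prop}

\begin{proof}
By \eqref{dbound} and Proposition~\ref{p.lim}, there is $R$ such that $\|W_0-I\|\le\frac14$ and $\|\widetilde W-I\|\le\frac12$ for $\Lambda\in\Omega$ with $|\Lambda|\ge R$. The operator $W_0-I$ is compact, since $d^{-1}$ and $\Theta$ vanish at infinity and $\Pi$ has rank one. Hence $\widetilde W$ is the sum of an invertible and a compact operator. Apply (A) and (B) on $\Omega\cap\{|\Lambda|\le R\}$. We conclude that $\widetilde W$ is invertible on the boundary of this set, and has total null multiplicity two in $\Omega$.

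By \eqref{elim1}--\eqref{elim2}, $\lambda-\Ac$ is invertible wherever $W$ is. Its inverse has only poles, with principal parts of finite rank. For fixed $\eps$ it is bounded on $\gamma\eps^3\Omega$ outside a neighborhood of the poles.

A Jordan chain of length $j$ at $0$ gives a polynomial $Y(\lambda)$ with $(\lambda-\Ac_a)Y(\lambda)=O(\lambda^j)$. Its low-frequency part is a root vector of $W$ of order at least $j$. It is nonzero at $\lambda=0$, because \eqref{elim1} shows that $\pi_o$ is injective on $\ker\Ac_a$. The vectors $Y_x,-Y_c$ form a chain of length two, which uses up the total multiplicity. So there is no other pole, the kernel is one-dimensional, and there is no longer chain. On the spectral complement the resolvent is uniformly bounded in $\gamma\eps^3\Omega$, and (C) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Constants may now depend on $\eps$, and we may assume $\beta<\frac12a\min u$. By \eqref{transp}, the forcing $F(t)$ in \eqref{forced} is $O(e^{-2\beta t}\|q\|_{\ZZ_a})$ in $\HH'_a$. Let $P_0$ be the spectral projection of $\Ac$ at $0$, so that $e^{t\Ac}P_0=(I+t\Ac)P_0$. Define $\ell_1$ and $\ell_2$ by
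\[
\ell_1Y_x+\ell_2Y_c=P_0Y(0)+\int_0^\infty(I-t\Ac)P_0F(t)\,dt .
\]
Duhamel's formula and Proposition~\ref{p.ext} give
\[
Y(t)=\ell_1Y_x+\ell_2(Y_c-tY_x)+O(e^{-\beta t}\|q\|_{\ZZ_a}).
\]

The difference $e^{t\Ac_E}q-\ell_1q_x-\ell_2(q_c-tq_x)$ is a solution of \eqref{lin}. We have just shown that its weighted stream function decays like $e^{-\beta t}$ in $H^1$, and its weighted surface elevation in $L^2$. Its vorticity then decays at the same rate by \eqref{omega} and \eqref{transp}, and its component $v$ does so by \eqref{weak}. This proves (iii). Applying (iii) to $q_x$ and $q_c$ shows that $\ell_1,\ell_2$ are dual to these vectors. Taking the Laplace transform of (iii) then gives (ii).
\end{proof}

\section{Spectral stability without weight}

We prove Theorem~\ref{t.nowt}. Fix a small $\eps$ and a number $\lambda$ with $\re\lambda>0$. Constants may depend on both. The idea is to solve the resolvent equation far ahead of the wave, where the coefficients are nearly constant, and to treat the remainder with the weight.

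1. Let $\chi_R(x)=\chi(x-R)$, where $\chi$ is smooth, vanishes for $x\le0$ and equals $1$ for $x\ge1$. Define $M^R$, $C^R$ and $\Ac^R$ from the coefficients $s+\chi_R(h-s)$ and $g+\chi_R(\tau-g)$. For these, $\delta\to0$ as $R\to\infty$.

By Proposition~\ref{p.low}(b) and compactness, $\lambda-\Ac^0_\mu$ is invertible on $\pi_o\HH'$, uniformly for $\mu\in[0,a]$. Together with \eqref{cross} and \eqref{Ri}, this shows that for large $R$ the operator $\lambda-\Ac^R_\mu$ is invertible for all $\mu\in[0,a]$. Fix such an $R$.

2. If $F\in\HH'$ has compact support in $x$, then $(\lambda-\Ac^R)^{-1}F\in\HH'_a$. We see this by the argument of Combes and Thomas \cite{CT}. By \eqref{Adiff}, the vector $(\lambda-\Ac^R_\mu)^{-1}e^{\mu x}F$ is analytic in $\mu$ in a complex neighborhood of $[0,a]$. For imaginary $\mu$ it equals $e^{\mu x}(\lambda-\Ac^R)^{-1}F$. Testing against compactly supported functions, we can continue this identity to $\mu=a$.

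3. Let $X\in\HH$ satisfy $(\lambda M-\D_xC)X=F\in\HH'$. This equation is local in $x$. The commutator of its operator with $\chi_{R+j}$ is compactly supported. It is bounded from $\HH$ to $\HH'$, by the integration by parts used for Lemma~\ref{l.comm}(b).

Let $X_1\in\HH$ solve $(\lambda M^R-\D_xC^R)X_1=\chi_{R+1}F$, so that $\|X_1\|_\HH\le K\|F\|$. Then $\chi_{R+1}X-X_1$ solves the truncated equation with a compactly supported right side. By step 2 it lies in $\HH_a$. Hence so does
\[
X_2=X-\chi_{R+2}X_1=(1-\chi_{R+2})X+\chi_{R+2}(\chi_{R+1}X-X_1).
\]
Now $X_2$ solves the original equation, with right side $(1-\chi_{R+2})F$ minus a commutator applied to $X_1$. This has norm at most $K\|F\|$ in $\HH'_a$. By Proposition~\ref{p.ext}, $\|X_2\|_{\HH_a}\le K\|F\|$.

The coefficients in \eqref{energy} are $O(e^{-2a|x|})$. So the bounds on $X_1$ and $X_2$ show that, for $Y=MX$,
\[
(\re\lambda)\|Y\|_*^2\le K\|F\|\,\|Y\|_*+K\|F\|^2 .
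\]
Thus $\lambda-\Ac$ is bounded below on $\HH'$ whenever $\re\lambda>0$. Boundary points of the spectrum are approximate eigenvalues, and large real $\lambda$ lie in the resolvent set. So $\Ac$ has no spectrum in $\re\lambda>0$.

4. The Laplace transforms of \eqref{forced} and \eqref{omega} express the resolvent of $\Ac_E$ in $\ZZ_0$ through the resolvents of $\Ac$ and of the transport operator. Both are analytic in $\re\lambda>0$, so $\Ac_E$ has no spectrum there. Finally, since $h$ is even, the reflection $x\mapsto-x$ preserves \eqref{ell} and carries $\Ac_E$ to $-\Ac_E$. This excludes the left half-plane. \qed

\section{Unstable currents}\label{s.inst}

We prove Theorem~\ref{t.inst}. The instability is inherited from the current. For the main classes of profiles, the instability of the current is known \cite{Yi,HL,RR,LZ}. Like those works we perturb a neutral wave, but we arrange the argument so that it needs no nondegeneracy of the zeros of $U''$.

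\begin{lemma}
Under the hypotheses of Theorem~\ref{t.inst}, problem \eqref{ray} has a nonzero solution with $\xi=k>0$ and $\im z>0$.
\end{lemma}

\begin{proof}
For real $\xi$ the problem is invariant under $(U,z)\mapsto(-U,-z)$ and under complex conjugation. So we may assume $U'>0$. For $\psi\in H^1(0,1)$ with $\psi(0)=0$, and $\im z>0$, put
\[
E_z(\psi)=\int|\psi'|^2+\int\frac{U''|\psi|^2}{V-z}-\Bigl(\frac g{z^2}-\frac{U'(1)}z\Bigr)|\psi(1)|^2 .
\]
We seek $z$ for which this form has a negative eigenvalue $-k^2$ in $L^2$. Products of such functions $\psi$ are H\"older continuous and vanish at $0$. So by the Plemelj--Privalov theorem, $E_z$ extends continuously to real $z<0$, in the norm of forms on $H^1$. Its last two terms are compact. For $z=V(s_c)$,
\begin{equation}\label{plem}
\im E_z(\psi)=\pi U''(s_c)|\psi(s_c)|^2/U'(s_c).
\end{equation}

Choose a closed interval $J\subset[0,1)$, possibly a point, as follows. If $U''$ takes both signs, let $J\subset(0,1)$ be an interval on which $U''=0$, such that $U''$ takes both signs in every neighborhood of $J$. If $U''\ge0$, let $J=[0,\inf\{s:U''(s)>0\}]$.

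For $z\in V(J)$ the form $E_z$ is real, and $E_z((V-z)_+)=-g<0$. So its lowest eigenvalue $-\nu(z)$ is negative. It is simple, being the ground state of a Sturm--Liouville problem. Hence $\nu$ extends continuously, with $\re\nu>0$, to a thin rectangle in $\im z\ge0$ whose base is a neighborhood of $V(J)$. If the lemma were false, $\im\nu$ would have one sign inside the rectangle. We show that it takes both signs.

At a point $z=V(s_c)$ of the base with $s_c>0$, the eigenfunction has $\psi(s_c)\ne0$ by Lemma~\ref{l.van}. By \eqref{plem}, $\im\nu$ has the sign of $-U''(s_c)$. This settles the first case. In the second case it provides a point where $\im\nu<0$. At points $z<V(0)$ of the base, $\nu$ is real and analytic. Differentiating \eqref{how} with respect to $z$, with $\xi^2=\nu$, gives
\[
\nu'(z)\int(z-V)^2Z^2=2\int(V-z)(Z'^2+\nu Z^2)>0 .
\]
So $\im\nu>0$ just above these points.
\end{proof}

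By Hurwitz's theorem, \eqref{ray} also has a solution $\psi(s)$ for $\xi=k+i\mu$ and a nearby value of $z$, if $\mu\in\{0,a\}$ and $\eps$ is small. The number $\lambda$ in \eqref{zdef} then has real part $k\im z+O(\eps)$, which is bounded below by a positive constant $\beta_0$.

Take a nonzero $\chi\in C_c^\infty(\R)$. Let $q_j$ be the perturbation with stream function
\[
\psi_j=\chi\bigl((x-j^2)/j\bigr)e^{i\xi x}\psi(s)
\]
and with $\eta_j=\psi_j|_{s=1}/z$. On its support the coefficients converge to those of the current as $j\to\infty$, and the derivatives of the cutoff are $O(1/j)$. So $\|(\lambda-\Ac_E)q_j\|_{\ZZ_\mu}/\|q_j\|_{\ZZ_\mu}\to0$. This proves Theorem~\ref{t.inst}. \qed

\appendix

\section{Weighted asymptotics for the profiles}\label{a.prof}

We prove Theorem~\ref{t.prof} by a fixed-point argument in the KdV scaling, in the manner of \cite[Appendix A]{PS}. With $h=s+f$, the weak form of \eqref{steady} is
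\begin{equation}\label{fweak}
\iint w^2\nabla f\cdot\nabla\phi-g\int f\phi|_{s=1}=\iint w^2N(\nabla f)\cdot\nabla\phi,
\end{equation}
where
\[
N_1(p)=\frac{p_1p_2}{1+p_2},\qquad
N_2(p)=p_2-\frac12+\frac{1+p_1^2}{2(1+p_2)^2}=\tfrac32p_2^2+\tfrac12p_1^2+O(|p|^3).
\]

Consider the form $\int w^2|f'|^2-g|f(1)|^2$ in $L^2(w^2ds)$, with $f(0)=0$. At $c=c_0$ it is nonnegative, by \eqref{burns} and the Cauchy--Schwarz inequality, and its kernel is spanned by $\zeta$. The derivative of its lowest eigenvalue with respect to $c$ is $2\int w_*\zeta'^2/I_0=1/\gamma$ there. We define $c(\eps)$ by requiring this eigenvalue to equal $\eps^2$. Let $\zeta_c$ be the normalized eigenfunction.

Regard $N$ in \eqref{fweak} as given. For $|\im\xi|\le2a$, the Fourier transform of the solution is
\[
\hat f=\frac{\zeta_c}{\eps^2+\xi^2}\int_0^1w^2\bigl(\hat N_2\zeta_c'-i\xi\hat N_1\zeta_c\bigr)ds+f^\perp ,
\]
where $f^\perp$ is orthogonal to $\zeta_c$. The spectral gap gives the case $j=0$ of the estimate
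\[
\|\D_s^j(i\xi f^\perp,\D_sf^\perp)\|_{L^2(0,1)}\le K\sum_{l\le j}(1+|\xi|)^{j-l}\|\D_s^l\hat N\|_{L^2(0,1)} .
\]
The other cases follow by induction from the differential equation for $f^\perp$.

Pass to the variable $\tilde x=\eps x$. Let $\mathcal Y$ be the space of pairs $p$ with $\cosh(2\alpha\tilde x)\,p\in H^m(S)$, with $p_1$ odd and $p_2$ even in $\tilde x$. Let $\mathcal T_\eps$ be the map $N\mapsto\eps^2\nabla f$, where $\nabla$ is still the unscaled gradient. The part $f^\perp$ contributes $O(\eps^2)$ to its norm on $\mathcal Y$. Since $2\alpha<1$, the multipliers $\eps^2\xi^j/(\eps^2+\xi^2)$ are $O(\eps^j)$ for $j=1,2$. Using $w_*^2\zeta'=1$, we find that $\mathcal T_\eps=\mathcal T_0+O(\eps)$ in operator norm, where
\[
\mathcal T_0N=(0,\zeta')\,I_0^{-1}(1-\D^2)^{-1}\int_0^1N_2\,ds .
\]

For $p=\eps^{-2}\nabla f$, equation \eqref{fweak} reads $p=\mathcal T_\eps[\eps^{-4}N(\eps^2p)]$. Since $H^m(S)$ is an algebra, the bracket is a smooth function of $p\in\mathcal Y$. On bounded sets it is within $O(\eps^2)$ of its quadratic part, in the $C^1$ sense. Because $\Theta-\Theta''=\frac32\Theta^2$, the limit equation has the solution $p_0=(0,A\Theta\zeta')$.

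The linearization of the limit equation at $p_0$ is the identity plus a compact operator. A null vector must have the form $(0,B\zeta')$, where $B$ is even, decays, and satisfies $B-B''=3\Theta B$. The decaying solutions of this equation are the multiples of the odd function $\Theta'$, so $B=0$. The contraction principle now gives a locally unique solution $p=p_0+O(\eps)$, and we set $H=\int_0^sp_2$.

For $\eps>0$, the operator $\mathcal T_\eps$ is obtained by inverting an elliptic boundary problem whose coefficients are smooth in $\eps$. The implicit function theorem therefore gives smooth dependence on $\eps$. \qed

\section{Neutral modes}\label{a.modes}

In its own frame, the wave has a stream function $\Psi$ with $\Psi(x,h(x,s))=-\int_0^sw$ and $\Psi_y=-u$. In the frame of the bottom its stream function is $\Psi+cy$. Differentiation at fixed $y$ gives
\[
\D_x(\Psi+cy)=uh_x,\qquad \D_c(\Psi+cy)=h-s+uh_c .
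\]
These are the stream functions in \eqref{modes}. Seen from a frame of fixed speed $c$, the wave of speed $c'$ is a function of $x-x_0-(c'-c)t$. Differentiating this family of exact solutions in $x_0$ and $c'$ shows that $q_x$ and $q_c-tq_x$ solve \eqref{lin}. They belong to $\ZZ_a$ by Theorem~\ref{t.prof}. The derivative in $c$ produces a factor $\tilde x$, which is absorbed by the gap between the exponents $2\alpha$ and $\alpha$.

Every member of the family has vorticity $U'(s)$. So the two modes have $\omega=-U''Z$, with $Z=h_x$ and $Z=h_c$ respectively. For the first, $uZ-\psi=0$. For the second, $\D_x(uZ-\psi)=-h_x$. Together with \eqref{Qt}, this shows that
\[
Y_x=M(uh_x,\,h_x),\qquad Y_c=M(h-s+uh_c,\,h_c)
\]
satisfy $\Ac Y_x=0$ and $\Ac Y_c=-Y_x$ in $\HH'_a$.

\end{document}
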